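\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}[prop]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[prop]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\cH}{\mathcal{H}}

\begin{document}

\title[Lyapunov norms and almost reducibility]
{Lyapunov norms, the maximum principle, and almost reducibility of
one-frequency cocycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of Avila's theorem that a regular one-frequency
analytic $\SL(2,\R)$ cocycle is almost reducible. A single argument covers
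all irrational frequencies, both zero and positive Lyapunov exponent, and
every strip narrower than the strip of regularity. The conjugacies are
obtained by factoring a Lyapunov norm on the boundary of the strip, and the
maximum principle forces the conjugated cocycles to approach a constant.
\end{abstract}


\maketitle

\section{Introduction}

The purpose of this paper is to derive the Almost Reducibility Conjecture,
now a theorem of Avila \cite{A2}, \cite{A3}, from classical function theory
in one variable. The proof is self-contained apart from textbook facts about
Hardy spaces, normal families and irrational rotations.

\subsection{Regularity and almost reducibility}

Let $\alpha\in\R\smallsetminus\Q$ and $A\in C^\omega(\R/\Z,\SL(2,\R))$. The
cocycle $(\alpha,A)$ is the map $(x,v)\mapsto(x+\alpha,A(x)v)$. Its iterates
are given by $A_0=\id$ and, for $n\geq 1$,
\[
A_n(z)=A(z+(n-1)\alpha)\cdots A(z),\qquad A_{-n}(z)=A_n(z-n\alpha)^{-1}.
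\]
Since the work of Herman \cite{H}, it has been fruitful to let the phase be
complex and to consider the Lyapunov exponents
\[
L(t)=\lim_{n\to\infty}\frac1n\int_0^1\ln\|A_n(x+it)\|\,dx .
\]
The cocycle is called \emph{regular} if $L(t)$ is constant near $t=0$
\cite{A1}. It is called \emph{almost reducible} if there are analytic maps
$B_j:\R/\Z\to\PSL(2,\R)$, extending holomorphically to one and the same
strip, such that $B_j(z+\alpha)A(z)B_j(z)^{-1}$ tends to a constant uniformly
in that strip \cite{A2}. Almost reducibility is what allows the theory of
cocycles close to constants (see \cite{E}, \cite{AJ}) to be applied. That it
should follow from a condition on the Lyapunov exponent was conjectured by
Avila and Jitomirskaya \cite{AJ}.

\begin{thm}[Avila]\label{main}
For every irrational $\alpha$ and every $A\in C^\omega(\R/\Z,\SL(2,\R))$,
regularity of $(\alpha,A)$ implies almost reducibility.
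\end{thm}

We prove it in the following more precise form. Fix $h>0$ such that $A$ is
holomorphic in a neighborhood of the closure of
\[
S=\{z\in\C:|\Im z|<h\}.
\]
A function $f$ is \emph{real-symmetric} if $f(\overline z)=\overline{f(z)}$,
where matrices are conjugated entry by entry.

\begin{thm}\label{precise}
Assume that $L(h)=L(0)$. Then there are $A_*\in\SL(2,\R)$ and real-symmetric
holomorphic maps $B_j:S\to\SL(2,\C)$ with $B_j(z+1)=\pm B_j(z)$ such that,
for every $0<\epsilon<h$,
\[
\lim_{j\to\infty}\ \sup_{|\Im z|\leq\epsilon}
\|B_j(z+\alpha)A(z)B_j(z)^{-1}-A_*\|=0 .
\]
Both the norm and the spectral radius of $A_*$ are equal to $e^{L(0)}$. If
$L(0)=0$, then $A_*$ is a rotation and the $B_j$ may be taken $1$-periodic.
\end{thm}

For a regular cocycle the hypothesis holds for all small $h$, so Theorem
\ref{main} follows.

\subsection{Earlier proofs}

Avila's proof of Theorem \ref{main} has three parts. Write
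$\beta=\limsup q_n^{-1}\ln q_{n+1}$, where the $q_n$ are the continued
fraction denominators of $\alpha$.
\begin{enumerate}
\item When $L(0)>0$, regularity implies uniform hyperbolicity \cite{A1}, and
the cocycle can be diagonalized.
\item When $L(0)=0$ and $\beta>0$, the proof in \cite{A2} uses periodic
approximation and the corona theorem.
\item When $L(0)=0$ and $\beta=0$, the proof in \cite{A3} estimates the angle
between the invariant directions of complex perturbations of the cocycle. It
relies on \cite{A1}, on the estimates of Bourgain and Jitomirskaya \cite{BJ},
on a Brownian motion argument and on Lagrange interpolation.
\end{enumerate}
Ge \cite{G} found another proof, through Aubry duality and almost
localization, for Schr\"odinger cocycles with trigonometric polynomial
potential and $\beta=0$. The argument below does not separate cases and uses
no result from these papers.

\begin{rem}
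Theorem \ref{main} is the step in \cite{A3} which completes the proof of the
Spectral Dichotomy for typical one-frequency Schr\"odinger operators. We do
not revisit the other steps. For $\beta=0$, the proof in \cite{A3} also bounds
the conjugacy by a power of the inverse of the error. That supplement is not
part of Theorem \ref{main}, and we do not recover it.
\end{rem}

\section{How the proof works}

Suppose for the moment that $L(h)=0$. On the two lines which form
$\partial S$ the iterates grow subexponentially. Hence there is a continuous
Hermitian norm on $\C^2$, depending on $z\in\partial S$, for which the cocycle
is almost an isometry (section \ref{boundary}). Such a norm can be written as
$v\mapsto\|B(z)v\|$ with $B$ holomorphic and invertible in $S$ (section
\ref{factor}). The matrix $B(z+\alpha)A(z)B(z)^{-1}$ is then holomorphic in
$S$, and its norm is close to $1$ on $\partial S$, hence everywhere (section
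\ref{strip}). But a holomorphic function which is almost unitary on an open
set is almost constant. The size of $B$ plays no role in this reasoning, which
is why no small divisors appear.

If $L(h)=L(0)>0$, the same construction gives a holomorphic matrix function
whose norm almost attains its supremum on the real line, and the conclusion is
the same. In both cases $B$ is only periodic up to a rotation, which is
removed at the very end (section \ref{periodic}).

The individual tools are known. Lyapunov norms come from Pesin theory. The one
in section \ref{boundary} is the one used by Bochi and Navas \cite{BN} to
conjugate a cocycle with zero exponents, continuously, close to isometries.
The factorization is due to Wiener and Masani \cite{WM} and to Helson and
Lowdenslager \cite{HL}, and we include a version of the standard Hilbert space
proof. It solves the Dirichlet problem for flat Hermitian metrics, for which
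see \cite{Do}, \cite{CS}, and \cite{W} for the annulus, where the unitary
monodromy also appears. The closest dynamical antecedent is Section 5 of
\cite{A3}. There a scalar Hilbert transform normalizes, on the boundary of a
strip, a conjugacy which straightens two given holomorphic directions, and a
rotation monodromy is removed by the same substitution as ours. What is new
here, as far as we know, is to take a Lyapunov norm as the boundary datum, so
that no invariant directions have to be found.

\section{Preliminary facts}\label{prelim}

We use the Euclidean operator norm. For $M\in\SL(2,\C)$ we have
$\|M^{-1}\|=\|M\|\geq1$, with $\|M\|=1$ exactly when $M$ is unitary, and
$\|M\|^2$ is the ratio of the two singular values. For $w\in\C$ we let
\[
R_w=\begin{pmatrix}\cos2\pi w&-\sin2\pi w\\ \sin2\pi w&\cos2\pi w\end{pmatrix}
=e^{2\pi wJ},\qquad J=\begin{pmatrix}0&-1\\1&0\end{pmatrix}.
\]

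\subsection{Boundary values}

Let $m$ be normalized Lebesgue measure on the boundary of the unit disk $\D$.
We need the following facts (see \cite{Du}). For $p=1,2$, non-tangential
limits identify the Hardy space $H^p(\D)$ with the space of functions in
$L^p(m)$ whose Fourier coefficients of negative index vanish. A product of two
$H^2$ functions is in $H^1$. An $H^1$ function is the Poisson integral of its
boundary values. In particular, a matrix function with entries in $H^1$
satisfies the maximum principle
\begin{equation}\label{max}
\sup\|M\|\leq\operatorname*{ess\,sup}_{\text{boundary}}\|M\| .
\end{equation}

The map $z\mapsto\tanh\frac{\pi z}{4h}$ is a real-symmetric conformal
isomorphism $S\to\D$. It extends conformally across $\partial S$, which it
sends onto $\partial\D\smallsetminus\{\pm1\}$. So bounded holomorphic
functions on $S$ also have non-tangential limits almost everywhere, and they
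satisfy \eqref{max}.

\subsection{Interior maxima}

The strong maximum principle fails for general matrix functions, but it holds
in $\SL(2,\C)$.

\begin{lemma}\label{rigid}
Let $M:S\to\SL(2,\C)$ be holomorphic. If $\|M\|$ attains its supremum at some
$z_0\in S$, then $M$ is constant.
\end{lemma}

\begin{proof}
Let $r=\|M(z_0)\|$. After multiplying on both sides by constants in $\SU(2)$,
we may assume that $M=\begin{pmatrix}a&b\\c&d\end{pmatrix}$ with $a(z_0)=r$.
Since $|a|\leq r$ in $S$, we have $a\equiv r$. The first row and the first
column have length at most $r$, so $b\equiv c\equiv0$, and then $d\equiv1/r$.
\end{proof}

\section{Boundary estimate}\label{boundary}

Regularity is not assumed until section \ref{periodic}.

\begin{lemma}\label{lyap}
For every $\gamma>L(h)$ there is a continuous, $1$-periodic, real-symmetric
map $P:\partial S\to\SL(2,\C)$ such that
\[
\|P(z+\alpha)A(z)P(z)^{-1}\|\leq e^\gamma,\qquad z\in\partial S .
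\]
\end{lemma}

\begin{proof}
Fix $L(h)<\gamma'<\gamma$. We first recall why the growth is uniform (compare
\cite{F}). Choose $l\geq1$ with $\int_0^1\ln\|A_l(x+ih)\|\,dx<l\gamma'$. Since
$l\alpha$ is irrational, the Birkhoff averages of the continuous function
$\ln\|A_l(x+ih)\|$ under $x\mapsto x+l\alpha$ converge uniformly to its
integral. So $\|A_{kl}(x+ih)\|\leq e^{kl\gamma'}$ for all $x$ and all large
$k$. As $A$ is bounded and real-symmetric, and inversion preserves the norm,
there is $C>0$ such that
\[
\|A_n(z)\|\leq Ce^{\gamma'|n|},\qquad n\in\Z,\ z\in\partial S .
\]
Therefore the series
\[
Q(z)=\sum_{n\in\Z}e^{-2\gamma|n|}A_n(z)^*A_n(z)
\]
converges uniformly on $\partial S$. Its sum is continuous, $1$-periodic,
real-symmetric and positive definite. From $A_n(z+\alpha)A(z)=A_{n+1}(z)$ we
get
\[
e^{-2\gamma}Q(z)\leq A(z)^*Q(z+\alpha)A(z)\leq e^{2\gamma}Q(z).
\]
In other words, the singular values of $N(z)=Q(z+\alpha)^{1/2}A(z)Q(z)^{-1/2}$
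lie in $[e^{-\gamma},e^\gamma]$. Let $P=(\det Q)^{-1/4}Q^{1/2}$. Then
$P(z+\alpha)A(z)P(z)^{-1}$ has determinant $1$ and is a scalar multiple of
$N(z)$. So the square of its norm is the ratio of the singular values of
$N(z)$, which is at most $e^{2\gamma}$.
\end{proof}

\section{Factoring a norm}\label{factor}

\begin{lemma}[Wiener--Masani factorization]\label{wm}
Let $P:\partial S\to\SL(2,\C)$ be bounded, measurable and real-symmetric. Then
there is a bounded, real-symmetric, holomorphic map $B:S\to\SL(2,\C)$ such
that $BP^{-1}$ is unitary almost everywhere on $\partial S$.
\end{lemma}

\begin{proof}
By the conformal map of section \ref{prelim}, we may replace $S$ by $\D$,
whose variable we call $\zeta$. Let $\cH$ be the real vector space of
$\C^2$-valued $H^2$ functions with real Taylor coefficients, with the inner
product
\[
\langle f,g\rangle=\int_{\partial\D}g^*P^*Pf\,dm .
\]
The integral is real because the integrand is real-symmetric. Since $P$ and
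$P^{-1}$ are bounded, the resulting norm is equivalent to the usual one. Thus
$\cH$ is a Hilbert space, and $\{f\in\cH:f(0)=0\}$ is a closed subspace of
codimension $2$. Let $f_1,f_2$ be an orthonormal basis of its orthogonal
complement, and let $F$ be the matrix with columns $f_1,f_2$. On $\partial\D$
define
\[
B=F^*P^*P .
\]

The entries of $B$ are in $L^2$. For $k\geq1$ and $v\in\R^2$, the coordinates
of $\int\zeta^kBv\,dm$ are $\langle\zeta^kv,f_1\rangle$ and
$\langle\zeta^kv,f_2\rangle$, and these vanish. So the entries of $B$ are in
$H^2$, and those of $BF$ are in $H^1$. On $\partial\D$ the matrix
$BF=(PF)^*(PF)$ is Hermitian, so its Fourier coefficients of positive index
vanish along with those of negative index. Hence $BF$ is equal to its mean,
which is the Gram matrix of $f_1,f_2$. That is,
\[
BF=\id .
\]

It follows that $B=F^{-1}$ is real-symmetric, and that $PF$ and its inverse
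$BP^{-1}$ are unitary almost everywhere on $\partial\D$. In particular $F$ and
$B$ have bounded boundary values, so they are bounded by \eqref{max}. The
bounded functions $\det F$ and $\det B=1/\det F$ have modulus $1$ on
$\partial\D$, hence modulus at most $1$ in $\D$. Thus $\det B$ is a constant
of modulus $1$, and it is real. Replacing $f_1$ by $-f_1$ if necessary, we get
$\det B=1$.
\end{proof}

\section{Conjugacies on the strip}\label{strip}

\begin{thm}\label{conj}
For every $\gamma>L(h)$ there are $\lambda\in\R$ and a bounded,
real-symmetric, holomorphic map $B:S\to\SL(2,\C)$ such that, for all $z\in S$,
\[
B(z+1)=R_\lambda B(z)\qquad\text{and}\qquad
\|B(z+\alpha)A(z)B(z)^{-1}\|\leq e^\gamma .
\]
\end{thm}

\begin{proof}
Take $P$ from Lemma \ref{lyap} and then $B$ from Lemma \ref{wm}. Almost
everywhere on $\partial S$ we have $B=VP$ with $V$ unitary. The bounded
holomorphic function $B(z+\alpha)A(z)B(z)^{-1}$ has boundary values
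\[
V(z+\alpha)\,P(z+\alpha)A(z)P(z)^{-1}\,V(z)^{-1},
\]
whose norm is at most $e^\gamma$. By \eqref{max}, the same bound holds in $S$.

Since $P$ is $1$-periodic, the bounded holomorphic function $B(z+1)B(z)^{-1}$
has unitary boundary values $V(z+1)V(z)^{-1}$. By \eqref{max} its norm is at
most $1$, and hence identically $1$. By Lemma \ref{rigid} it is constant.
This constant is real, unitary and of determinant $1$, so it is a rotation
$R_\lambda$.
\end{proof}

\section{Periodic conjugacies}\label{periodic}

\begin{proof}[Proof of Theorem \ref{precise}]
Write $L=L(0)=L(h)$. Apply Theorem \ref{conj} with $\gamma=L+1/j$, and call
the resulting maps $W_j$. Since $R_{1/2}=-\id$, we can write
\[
W_j(z+1)=\pm R_{\lambda_j}W_j(z),\qquad|\lambda_j|\leq\tfrac14 .
\]
The functions $M_j(z)=W_j(z+\alpha)A(z)W_j(z)^{-1}$ satisfy
\begin{equation}\label{twist}
\|M_j(z)\|\leq e^{L+1/j},\qquad
M_j(z+1)=R_{\lambda_j}M_j(z)R_{-\lambda_j},\qquad z\in S .
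\end{equation}
By Montel's theorem we may pass to a subsequence along which the sign $\pm$ is
fixed, $\lambda_j\to\lambda$, and $M_j$ converges uniformly on compact subsets
of $S$. The limit $M:S\to\SL(2,\C)$ is holomorphic and real-symmetric, and
$\|M\|\leq e^L$.

We claim that $M$ is constant. For real $x$ and $n\geq1$ we have
\[
A_n(x)=W_j(x+n\alpha)^{-1}M_j(x+(n-1)\alpha)\cdots M_j(x)W_j(x).
\]
For fixed $j$ the map $W_j$ is bounded, so letting $n\to\infty$ gives
$\sup_{\R}\|M_j\|\geq e^{L(0)}=e^L$. By \eqref{twist}, $\|M_j\|$ is
$1$-periodic, so this supremum is attained in $[0,1]$. In the limit,
$\max_{[0,1]}\|M\|\geq e^L$. Thus $\|M\|$ attains its supremum inside $S$, and
by Lemma \ref{rigid}, $M$ is a constant matrix in $\SL(2,\R)$, of norm $e^L$.

By \eqref{twist}, $M$ commutes with
$R_\lambda=\cos(2\pi\lambda)\,\id+\sin(2\pi\lambda)J$. As $|\lambda|\leq1/4$,
either $\lambda=0$ or $M$ commutes with $J$. In both cases $M$ commutes with
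$R_{\lambda z}$ for every $z\in\C$. Now let
\[
B_j(z)=R_{-\lambda_jz}W_j(z).
\]
These maps are holomorphic and real-symmetric, with $B_j(z+1)=\pm B_j(z)$, and
\[
A^{(j)}(z):=B_j(z+\alpha)A(z)B_j(z)^{-1}
=R_{-\lambda_j(z+\alpha)}M_j(z)R_{\lambda_jz}
\]
converges on compact subsets of $S$ to
\[
R_{-\lambda(z+\alpha)}MR_{\lambda z}=R_{-\lambda\alpha}M=:A_* .
\]
Since the $A^{(j)}$ are $1$-periodic, the convergence is uniform on
$|\Im z|\leq\epsilon$ for every $\epsilon<h$. This proves almost reducibility.

It remains to describe $A_*$. We have $\|A_*\|=\|M\|=e^L$. Each
$(\alpha,A^{(j)})$ is conjugate to $(\alpha,A)$, so it has Lyapunov exponent
$L$, and by subadditivity $\sup_{\R}\|A^{(j)}_n\|\geq e^{nL}$ for every
$n\geq1$. Letting $j\to\infty$ gives $\|A_*^n\|\geq e^{nL}$, so the spectral
radius of $A_*$ is $e^L$. If $L=0$ then $A_*\in\SO(2,\R)$. In that case, if
the sign is $-$, we replace $B_j(z)$ by the $1$-periodic map $R_{z/2}B_j(z)$,
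which changes the limit to $R_{\alpha/2}A_*$.
\end{proof}

\end{document}
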